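\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\title{A Nonlinear Counterexample to the Multiphase Game Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \Pat's Multiphase Game, Alice holds $S_1,\dots,S_k\subseteq[n]$, Bob holds $T\subseteq[n]$, and they must decide whether $S_i\cap T=\emptyset$. Bob first receives private advice from a player who sees all the sets but not $i$. Ko and Weinstein proved that with $o(k)$ bits of advice, a restricted class of protocols needs $\Omega(\sqrt n)$ communication. They left open the conjecture that all protocols need $n^\eps$, for an absolute constant $\eps>0$.

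We disprove this conjecture. For every $\eps>0$ and $k\ge n^{O(\log(1/\eps))}$, we give a deterministic two-round protocol with $k/n$ bits of advice and $n^\eps$ communication. For $k\ge n^{O(\log\log n)}$, advice $o(k)$ and communication $O(\log n\log\log n)$ suffice, which is optimal up to the $\log\log n$ factor. We also extend the $\Omega(\sqrt n)$ lower bound to a wider class of protocols.

The same construction gives depth-2 circuits with arbitrary gates and $n^{2-\Omega(1)}$ wires for \emph{every} $n\times n$ linear operator over $\F_2$, refuting a conjecture of Jukna and Schnitger. The game with near-linear advice, and the Multiphase Conjecture for data structures, remain open.
\end{abstract}

\section{Introduction}

No explicit dynamic problem is known to require more than polylogarithmic time in the cell-probe model. The standard candidate for a polynomial bound is the \emph{Multiphase problem} of \Pat~\cite{Pat10}:
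\begin{itemize}
\item \textbf{Phase I:} Sets $\vec S=S_1,\dots,S_k\subseteq[n]$ are preprocessed.
\item \textbf{Phase II:} A set $T\subseteq[n]$ arrives, and the memory is updated using $nt_u$ probes.
\item \textbf{Phase III:} Given $i\in[k]$, one must decide with $t_q$ probes whether $S_i$ meets $T$.
\end{itemize}
The \emph{Multiphase Conjecture} asserts that $\max\{t_u,t_q\}\ge n^{\Omega(1)}$ for some polynomial $k$. \Pat\ suggested proving it through a Number-On-Forehead (NOF) problem, the \emph{Multiphase Game}. Alice sees $(\vec S,i)$, Bob sees $(T,i)$, and Charlie sees $(\vec S,T)$. Charlie sends advice $U$ to Bob alone. Alice and Bob then exchange a transcript $\Pi$ that decides whether $S_i\cap T=\emptyset$.

The main theorem of Ko and Weinstein~\cite{KW20} is that $|\Pi|=\Omega(\sqrt n)$ when $k=\omega(n)$ and $|U|=o(k)$, provided the protocol is \emph{restricted}: Alice speaks first, and after her first message she consults no set other than $S_i$. Their goal was the following statement about all protocols. We spell out the quantifiers as they are used in \cite[Section~5]{KW20}.

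\begin{conj}[Multiphase Game Conjecture {\cite[Conjecture 1.1]{KW20}}]\label{conj}
There is $\eps>0$ such that for every polynomial $k=\omega(n)$, every protocol with $|U|=o(k)$ has $|\Pi|>n^\eps$.
\end{conj}

Our main result is that this is false. Throughout, $C$ is a sufficiently large absolute constant, $\eps\in(0,1/2]$ is an arbitrary constant, and $n$ is sufficiently large.

\begin{theorem}[Main]\label{thm:main}
The Multiphase Game has deterministic protocols with
\begin{enumerate}
\item[(a)] $|U|\le k/n$ and $|\Pi|\le n^\eps$, whenever $k\ge n^{C\log(1/\eps)}$;
\item[(b)] $|U|=o(k)$ and $|\Pi|=O(\log n\log\log n)$, whenever $k\ge n^{C\log\log n}$.
\end{enumerate}
In both, Bob sends one message and Alice announces the answer. The same bounds hold with inner product modulo $2$ in place of disjointness.
\end{theorem}

Only one bit sent by Alice depends on $\vec S$, but it comes after Bob's message. We complement Theorem~\ref{thm:main} by strengthening the lower bound of \cite{KW20}. Say that a protocol has \emph{side information $L$} if Alice uses, besides $i$ and $S_i$, only an $L$-bit summary of $\vec S$. The summary may depend on $i$, and she does not have to send it.

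\begin{theorem}[Lower bound with side information]\label{thm:lb}
If $k\ge200(|U|+n)$, then every deterministic protocol with side information $L$ satisfies
\[
|\Pi|+\frac{200\,(|U|+n)}{k}\cdot L\ \ge\ \frac{\lfloor\sqrt n\rfloor}{200}.
\]
\end{theorem}

Restricted protocols have $L\le|\Pi|$, so this contains the theorem of \cite{KW20}. Every protocol has $L\le2^{|\Pi|}$, so $|\Pi|\ge\frac12\log n-O(1)$, and Theorem~\ref{thm:main}(b) is optimal up to a factor $O(\log\log n)$. For $|U|\le k/n$ and $k\ge n^2$, the $\Omega(\sqrt n)$ bound survives $L=\Omega(n^{3/2})$, whereas the protocol of Theorem~\ref{thm:main}(a) has $L=n^{O_\eps(1)}$.

Two weaker conjectures are not refuted here. First, for a \emph{fixed} exponent $k=n^\gamma$ we obtain communication $n^{2^{-\Omega(\gamma)}}$, not $n^{o(1)}$. Second, \Pat's reduction only needs hardness against advice of length $n^{1+\delta}$, which is much shorter than ours.

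\paragraph{Implications to dynamic data structures.}
Ko and Weinstein deduce that, for any word size $w$ and any amount of preprocessing, a \emph{semi-adaptive} data structure has $nt_u=\Omega(k/w)$ or $t_q=\Omega(\sqrt n/w)$. Such a structure reads Phase~I cells first and updated cells afterwards. Their tradeoff fails if the order is reversed.

\begin{theorem}\label{thm:dyn}
The Multiphase problem has deterministic cell-probe data structures with $nt_u=o(k/w)$ and
\begin{enumerate}
\item[(a)] $t_q=(\log n)^{O_\eps(1)}$, for $w=\lceil n^\eps\rceil$ and any polynomial $k\ge n^{C\log(1/\eps)}$;
\item[(b)] $t_q=2^{O((\log\log n)^2)}$, for some $w=O(\log^2n)$ and $k=\lceil n^{C\log\log n}\rceil$.
\end{enumerate}
They use at most $2^w$ cells. A query reads updated cells non-adaptively, and then a single Phase~I cell.
\end{theorem}

\paragraph{Implications to circuits and linear operators.}
Jukna and Schnitger~\cite{JS10} showed that some $n\times n$ linear operators over $\F_2$ need $\Omega(n^2/\log n)$ wires in depth two if either layer of gates is linear. They conjectured the same bound for arbitrary gates. Part (a) below refutes this.

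\begin{theorem}\label{thm:ops}
Let $A$ be any $0/1$ matrix. Consider the map $x\mapsto Ax$ on $x\in\{0,1\}^n$, over $\F_2$ or over the Boolean semiring.
\begin{enumerate}
\item[(a)] If $A$ is $n\times n$, the map has a depth-2 circuit with arbitrary gates and $n^{2-\Omega(1)}$ wires.
\item[(b)] If $A$ has $k\ge n^{C\log(1/\eps)}$ rows, then $x$ can be stored in $k/n^{\Omega_\eps(1)}$ bits so that each entry of $Ax$ is found by $n^\eps$ non-adaptive bit probes.
\item[(c)] If $A$ is $n\times n$, then after polynomial preprocessing a deterministic word RAM computes each product $Ax$ in worst-case time $n^{2-\Omega(1/\log\log n)}$.
\end{enumerate}
\end{theorem}

\paragraph{Comparison to previous work.}
The best earlier protocol we know of is that of Chattopadhyay, Edmonds, Ellen and Pitassi~\cite{CEEP16}. It uses $O(\sqrt n\log k)$ bits of advice and communication, and so only reaches the complexity of disjointness under product distributions. Dvo\v r\'ak and Loff~\cite{DL20} extended the semi-adaptive lower bound to other functions, obtaining $\Omega(n/w)$ for inner product. Ko~\cite{Ko25} proved that a random linear operator needs $\Omega(\min\{\log(k/s),n/\log s\})$ probes with space $s$, and a corresponding bound for the inner product game. He later used a restricted game to prove $\Omega((\log n/\log\log n)^2)$ dynamic lower bounds~\cite{Ko26a,Ko26b}, and lists the unrestricted game as open in~\cite{Ko26b}.

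Drucker~\cite{Dru12} showed that arbitrary gates help when a matrix only has to be applied to unit vectors. Part (c) of Theorem~\ref{thm:ops} should be compared with the amortized randomized bound $n^2/2^{\Omega(\sqrt{\log n})}$ of Larsen and Williams~\cite{LW17} for the Boolean semiring.

Several of our tools are borrowed. Splitting a polynomial into a part one player can evaluate and a low-degree remainder goes back to work on simultaneous messages and private information retrieval~\cite{BGKL03,WY05}; see also~\cite{CLP17}. Our starting point was the result of Liu, Vaikuntanathan and Wee~\cite{LVW17} that nonlinear reconstruction can beat the counting bound for linear schemes. We use the designs of Nisan and Wigderson~\cite{NW94}, and our use of majority is analogous to modulus amplification~\cite{BT94}. The proof of Theorem~\ref{thm:lb} combines the conditioning argument of~\cite{KW20} with a corruption bound, as in~\cite{BFS86,DL20}.

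\section{Technical Overview}

View the sets $S_i$ as the rows of a matrix $A$, and $T$ as a Boolean vector $x$. We label rows by the points $y$ of a grid with side $q$, and look for an identity
\[
h_y(\phi_y(x))=\ip{A_y,x}+z(y).
\]
Here $\phi_y$ is a short linear sketch, the decoder $h_y$ depends on $A$, and the error $z$ lies in a fixed low-dimensional space $Z$ of functions on the grid. Charlie describes $z$ to Bob, who sends $\phi_y(x)$ and $z(y)$ to Alice. Linear decoders cannot work, as they have too few coefficients to describe $A$. Ours are built in two steps.

\medskip\noindent$\bullet$ \textbf{A noisy estimate of every bit.}
Each column $j$ gets a set $D_j$ of $d=O(\log n)$ grid variables, and these sets have small pairwise intersections. An entry of the sketch is $\psi=\sum_jx_ju_j(y)$, where $u_j$ has one linear factor for each variable of $D_j$. Every other term of $\psi$ misses most variables of $D_j$. So $\psi/u_j$ equals $x_j$ plus noise of negative degree in $D_j$.

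\medskip\noindent$\bullet$ \textbf{Rounding the estimates.}
Apply the majority polynomial to about $q/2$ such estimates. Because $x_j$ is $0$ or $1$, all terms with fewer than $q/4$ noise factors cancel. We multiply the result by the Lagrange polynomial of a grid point, which clears the denominators if the linear factors are chosen suitably. Each remaining error term has lost a constant fraction of its degree in most variables of $D_j$. Such terms span an $e^{-\Omega(d)}$ fraction of all functions, which pays for a union bound over $j$.

\section{Preliminaries}

\subsection{Probability and Information Theory}
Logarithms and entropies are in base $2$. We use the chain rule for mutual information and two standard facts.

\begin{fact}[Chernoff]\label{chernoff}
A binomial variable $X$ with mean $\mu$ satisfies $\Pr[X\le\mu/2]\le e^{-\mu/8}$ and $\Pr[X\ge2\mu]\le e^{-\mu/3}$.
\end{fact}

\begin{fact}[Pinsker]
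The total variation distance between $P$ and $Q$ is at most $\sqrt{\mathsf D_{KL}(P\|Q)}$.
\end{fact}

\subsection{NOF Communication Models}
For each $i$, Alice and Bob follow a binary protocol tree of depth at most $|\Pi|$, whose last bit is the answer. Alice's bits depend on $\vec S$, and Bob's depend on $(T,U)$. The advice has a fixed length $|U|$.

\begin{definition}
A protocol has \emph{side information $L$} if for each $i$ there is a function $W_i(\vec S)$, taking at most $2^L$ values, such that each of Alice's bits is determined by $i$, $S_i$, $W_i$ and the transcript so far.
\end{definition}

For a restricted protocol, take $W_i$ to be Alice's first message; then $L\le|\Pi|$. For a general protocol, let $W_i$ list her bit at each of her nodes; then $L\le2^{|\Pi|}$.

\section{Upper Bound for 3-party NOF Protocols}

\paragraph{Notation.}
We make no attempt to optimize constants. Fix an integer $\lambda$ with $10^5\le\lambda\le\ln n$. It matters only from Section~\ref{sec:dyn} on, and equals $10^5$ unless specified. Let $d$ be the least multiple of $\lambda$ with $d\ge10^5\ln n$. Let $q$ be a positive multiple of $8$, let $\F$ be a field with at least $q$ elements, and fix $\Omega\subseteq\F$ of size $q$. Put
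\[
\cY=\Omega^{[d]\times[128]},\qquad K=|\cY|=q^{128d},\qquad t=q^{\lceil4d/q\rceil}.
\]
We use two choices of $q$.
\begin{itemize}
\item \textbf{Setting A:} $q$ is the least multiple of $8$ with $(\ln q)/q\le\eps/10^6$. Then $t\le qn^{\eps/2}$ and $K=n^{O(\log(1/\eps))}$.
\item \textbf{Setting B:} $q=8d$. Then $t=q=O(\log n)$ and $K=n^{O(\log\log n)}$.
\end{itemize}

A monomial in the variables $y_{a,b}$, $(a,b)\in[d]\times[128]$, is \emph{reduced} if all its exponents are less than $q$. The $K$ reduced monomials form a basis of the functions $\cY\to\F$. Rewriting a polynomial in this basis does not raise its degree in any variable. For a set $D$ of variables, call a reduced monomial \emph{$D$-light} if at most $|D|/16$ variables of $D$ have exponent at least $7q/8$. By Fact~\ref{chernoff},
\begin{equation}\label{eq:light}
\text{at most an $e^{-|D|/64}$ fraction of the reduced monomials are $D$-light.}
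\end{equation}

All our upper bounds come from the following lemma.

\begin{lemma}[Decomposition]\label{lem:main}
There are linear maps $\phi_y:\F^n\to\F^t$, for $y\in\cY$, and a subspace $Z\subseteq\F^{\cY}$ with $\dim Z\le K/n^{1000}$, such that the following holds. For every $A\in\F^{\cY\times[n]}$ there are polynomials $h_y:\F^t\to\F$ of degree less than $q/2$ such that, for every $x\in\{0,1\}^n$, the function
\[
z(y)=h_y(\phi_y(x))-\ip{A_y,x}
\]
belongs to $Z$.
\end{lemma}

\subsection{The Sketch and the Error Space}

Cut $[d]$ into $d/\lambda$ consecutive \emph{windows} of length $\lambda$.

\begin{claim}\label{cl:code}
There are words $\sigma_1,\dots,\sigma_n\in[128]^d$, any two of which agree in at most $d/32$ positions. Moreover, all their windows belong to a set $\cI\subseteq[128]^\lambda$ of size at most $e^{\lambda/384}$.
\end{claim}
\begin{proof}
By Fact~\ref{chernoff}, a fixed word of $[128]^\lambda$ agrees in more than $\lambda/64$ positions with at most an $e^{-\lambda/384}$ fraction of all words. So we can greedily choose a set $\cI$ of $N=\lfloor e^{\lambda/384}\rfloor$ words with pairwise agreement at most $\lambda/64$. Note that $N\ge e^{\lambda/400}\ge2^{128}$.

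Let $\ell=d/\lambda$. A fixed word of $\cI^\ell$ agrees in more than $\ell/64$ windows with at most a $2^\ell N^{-\ell/64}\le N^{-\ell/128}$ fraction of $\cI^\ell$. A second greedy choice gives at least $N^{\ell/128}\ge e^{d/51200}\ge n$ words, any two of which share at most $\ell/64$ windows. Two of them agree in at most $(\ell/64)\lambda+\ell(\lambda/64)=d/32$ positions.
\end{proof}

Let $D_j=\{y_{a,\sigma_j(a)}:a\in[d]\}$. Define $Z$ to be the span of the monomials that are $D_j$-light for at least one $j$. By \eqref{eq:light},
\[
\dim Z\le ne^{-d/64}K\le K/n^{1000}.
\]

Next, partition $[d]$ into $\lceil4d/q\rceil$ \emph{groups} of size at most $q/4$; these are unrelated to the windows. A \emph{shift} is a vector $\tau\in\Omega^d$ that is constant on each group, so there are $t$ shifts. The sketch has one entry for each shift:
\[
u_{j,\tau}(y)=\prod_{a=1}^d\bigl(y_{a,\sigma_j(a)}-\tau_a\bigr),
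\qquad
\phi_y(x)_\tau=\sum_{j=1}^nx_j\,u_{j,\tau}(y).
\]

Put $g=q/4$ and $r=2g-1$. For $v\in\cY$, let
\[
\delta_v(y)=\prod_{a,b}\ \prod_{\omega\in\Omega\setminus\{v_{a,b}\}}\frac{y_{a,b}-\omega}{v_{a,b}-\omega}.
\]
On $\cY$, this is the indicator function of $v$.

\begin{claim}\label{cl:factor}
For every $v\in\cY$ and $j\in[n]$ there are shifts $\tau^1,\dots,\tau^r$ and a polynomial $R$ such that $\delta_v=R\prod_{l=1}^ru_{j,\tau^l}$, and $R$ has degree $q-1-r$ in each variable of $D_j$.
\end{claim}
\begin{proof}
As $a$ ranges over one group, $v_{a,\sigma_j(a)}$ takes at most $q/4$ values. Choose $r\le3q/4$ distinct other elements of $\Omega$ as the values of $\tau^1,\dots,\tau^r$ on that group. Then, for every $a$, the polynomials $y_{a,\sigma_j(a)}-\tau^l_a$ with $l\in[r]$ are distinct linear factors of $\delta_v$.
\end{proof}

\subsection{Rounding by Majority}

Let $\Maj(w)=\sum_{J\subseteq[r]}c_J\prod_{l\in J}w_l$ be the multilinear integer polynomial that computes majority on $\{0,1\}^r$. Define its homogenization
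\[
M(u;\psi)=\sum_{J\subseteq[r]}c_J\prod_{l\in J}\psi_l\prod_{l\notin J}u_l .
\]

\begin{claim}\label{cl:maj}
For $\xi\in\{0,1\}$ there are integers $c_{\xi,J}$ such that, as polynomials in $u_1,\dots,u_r,\eta_1,\dots,\eta_r$,
\[
M(u;\xi u+\eta)=\xi\prod_{l=1}^ru_l+\sum_{|J|\ge g}c_{\xi,J}\prod_{l\in J}\eta_l\prod_{l\notin J}u_l .
\]
\end{claim}
\begin{proof}
Expand $\Maj(\xi+w_1,\dots,\xi+w_r)-\xi=\sum_Jc_{\xi,J}\prod_{l\in J}w_l$. Given $J$ with $|J|<g$, set $w_l=1-2\xi$ for $l\in J$ and $w_l=0$ otherwise. This flips fewer than half of the inputs, so the left side is $0$. By induction on $|J|$, we get $c_{\xi,J}=0$ whenever $|J|<g$. Now substitute $w_l=\eta_l/u_l$ and multiply by $\prod_lu_l$.
\end{proof}

The identity has integer coefficients, so it holds over every field.

\begin{claim}\label{cl:error}
Fix $v,j$, and take $\tau^1,\dots,\tau^r$ and $R$ from Claim~\ref{cl:factor}. Let $J\subseteq[r]$ have size $e\ge g$, and let $j_l\ne j$ for each $l\in J$. Then
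\[
P=R\prod_{l\in J}u_{j_l,\tau^l}\prod_{l\notin J}u_{j,\tau^l},
\]
as a function on $\cY$, belongs to $Z$.
\end{claim}
\begin{proof}
For $a\in[d]$, let $m_a$ count the $l\in J$ with $\sigma_{j_l}(a)=\sigma_j(a)$. The degree of $P$ in $y_{a,\sigma_j(a)}$ is at most
\[
(q-1-r)+m_a+(r-e)=q-1-(e-m_a).
\]
By Claim~\ref{cl:code}, $\sum_am_a\le ed/32$. Hence at most $d/16$ positions $a$ have $m_a>e/2$. At every other position, the degree is at most $q-1-g/2<7q/8$. Reduction raises no degree, so $P$ is a combination of $D_j$-light monomials.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
For each pair $(v,j)$, fix $R$ and $\tau^1,\dots,\tau^r$ as in Claim~\ref{cl:factor}. For $y\in\cY$ and $\psi\in\F^t$, define
\[
H_{v,j}(y,\psi)=R(y)\cdot M\bigl(u_{j,\tau^1}(y),\dots,u_{j,\tau^r}(y);\ \psi_{\tau^1},\dots,\psi_{\tau^r}\bigr),
\]
\[
h_y(\psi)=\sum_{v\in\cY}\sum_{j\in[n]}A_{v,j}\,H_{v,j}(y,\psi).
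\]
The polynomial $h_y$ does not depend on $x$, and has degree at most $r<q/2$.

Fix $x\in\{0,1\}^n$ and a pair $(v,j)$. We have $\phi_y(x)_{\tau^l}=x_ju_{j,\tau^l}(y)+\eta_l(y)$, where $\eta_l=\sum_{j'\ne j}x_{j'}u_{j',\tau^l}$. Claims~\ref{cl:maj} and~\ref{cl:factor}, with $\xi=x_j$, give
\[
H_{v,j}(y,\phi_y(x))=x_j\,\delta_v(y)+\sum_{|J|\ge g}c_{x_j,J}\,R(y)\prod_{l\in J}\eta_l(y)\prod_{l\notin J}u_{j,\tau^l}(y).
\]
After expanding the $\eta_l$, the last sum is a linear combination of the functions in Claim~\ref{cl:error}, so it lies in $Z$. Multiply by $A_{v,j}$ and sum over $(v,j)$. The first terms add up to $\sum_{v,j}A_{v,j}x_j\delta_v(y)=\ip{A_y,x}$.
\end{proof}

\subsection{Proof of the Main Theorem}

Let $\F$ be finite and let $A\in\F^{k\times n}$ with $k\ge K$. Pad $A$ with zero rows, and split it into at most $2k/K$ \emph{blocks} of $K$ rows. Label the rows of each block by $\cY$. Lemma~\ref{lem:main} gives each row $i$, with label $y$, a decoder $h_i$ such that
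\begin{equation}\label{eq:row}
\ip{A_i,x}=h_i(\phi_y(x))-z(y),
\end{equation}
where $z\in Z$ is the error function of the block containing $i$. This yields a protocol for $\ip{A_i,x}$.
\begin{enumerate}
\item Charlie, who knows $A$ and $x$, sends Bob the coordinates of each block's error function in a fixed basis of $Z$. This takes at most $2k/n^{1000}$ field elements.
\item Bob, who knows $x$ and $i$, sends Alice $\phi_y(x)$ and $z(y)$. This takes $t+1$ field elements.
\item Alice, who knows $A$ and $i$, evaluates \eqref{eq:row}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be the indicator vector of $T$.

(a) Use Setting A over $\F_p$, for a prime $p\in(n,2n]$. Let $A_i$ be the indicator vector of $S_i$. Alice learns $|S_i\cap T|$, which answers both problems. The advice has $O(k\log n/n^{1000})\le k/n$ bits, and the communication is $O(qn^{\eps/2}\log n)\le n^\eps$. Alice needs only the coefficients of $h_i$, of which there are at most $(t+1)^{q/2}=n^{O_\eps(1)}$.

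(b) Use Setting B over a field of characteristic $2$ with $q\le|\F|<2q$. Bob's message has $O(q\log q)=O(\log n\log\log n)$ bits. This settles inner product modulo $2$.

For disjointness, fix a list of $3n|\F|$ vectors $\rho\in\F^n$ such that, for each nonempty $X\subseteq[n]$, at most $6n$ of them have $\sum_{j\in X}\rho_j=0$. A random list has this property with probability at least $1-2^ne^{-n}>0$, by Fact~\ref{chernoff}. Call $i$ \emph{exceptional} for $\rho$ if $S_i\cap T\neq\emptyset$ but $\sum_{j\in S_i\cap T}\rho_j=0$. By averaging, some $\rho$ in the list has at most $2k/q$ exceptional indices.

Charlie sends Bob the name of this $\rho$ and the set of exceptional indices, using $O(\log n+k\log q/q)=o(k)$ bits. The players run the protocol above with $A_{i,j}=\rho_j$ for $j\in S_i$, and $A_{i,j}=0$ otherwise. Bob appends to his message the name of $\rho$ and a bit saying whether $i$ is exceptional, which costs $O(\log n)$ bits. The sets intersect exactly when $i$ is exceptional or $\ip{A_i,x}\ne0$.
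\end{proof}

\subsection{Multiphase Upper Bound for Data Structures}\label{sec:dyn}

A query cannot read all of the advice. The windows let it recover $z(y)$ locally.

\begin{lemma}[Local evaluation]\label{lem:local}
Every $z\in Z$ can be stored in at most $de^{-\lambda/100}K$ field elements, so that each value $z(y)$ is determined by at most $dq^{2\lambda}$ of them. Their positions depend only on $y$.
\end{lemma}
\begin{proof}
A window together with a word $\iota\in\cI$ specifies a set $D$ of $\lambda$ variables $y_{a,\iota(a)}$, where $a$ ranges over the window. There are at most $de^{\lambda/384}$ such sets. Each $D_j$ is a disjoint union of some of them, so by averaging, every $D_j$-light monomial is $D$-light for one of them. Grouping the monomials of $z$ accordingly gives
\[
z(y)=\sum_D\sum_\mu\mu(y)\,z_{D,\mu}(y).
\]
Here $\mu$ ranges over the $D$-light monomials in the variables of $D$, and $z_{D,\mu}$ involves only variables outside $D$. By \eqref{eq:light}, there are at most $e^{-\lambda/64}q^\lambda$ choices of $\mu$ for each $D$.

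Store the table of $K/q^\lambda$ values of each $z_{D,\mu}$. The total size is at most $de^{\lambda/384-\lambda/64}K\le de^{-\lambda/100}K$. To evaluate $z(y)$, read one entry from each table. There are at most $de^{\lambda/384}q^\lambda\le dq^{2\lambda}$ tables.
\end{proof}

Fix also an \emph{information set} for $Z$: a set of $\dim Z$ points of $\cY$ whose values determine any $z\in Z$.

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Take $\lambda=\lceil500\ln\ln n\rceil$ and $\F=\F_p$ with $p\in(n,2n]$. Use Setting A for (a) and Setting B for (b). For large enough $C$ we have $k\ge K^2$. In both cases, one word can hold a pair $(i,\psi)\in[k]\times\F_p^t$ with room to spare.

In Phase I, store the matrix $A$ and the table of all values $h_i(\psi)$.

In Phase II, compute all the sketches $\phi_y(x)$ and write them in $K$ cells. For each block, and each row $i$ whose label $y$ is in the information set, read $A_i$ and $h_i(\phi_y(x))$. This takes $O(kn/n^{1000})$ probes in total, and by \eqref{eq:row} it determines every block's error function. Write these functions as in Lemma~\ref{lem:local}, packing $\Theta(w/\log n)$ field elements per cell. They occupy $O(kde^{-\lambda/100}\log n)=o(k)$ bits. So Phase II makes $o(k/w)$ probes.

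In Phase III, read $\phi_y(x)$ and the at most $dq^{2\lambda}$ cells that determine $z(y)$. Then read $h_i(\phi_y(x))$ and apply \eqref{eq:row}. The stated bounds on $t_q$ follow from $q=O_\eps(1)$ in Setting A and $q=O(\log n)$ in Setting B.
\end{proof}

\section{Implications for Linear Operators}

We prove Theorem~\ref{thm:ops}. It suffices to find the entries of $Ax$ over the integers, since these determine the product over $\F_2$ and over the Boolean semiring.

For square matrices, cut $x$ into \emph{chunks} $x^{(1)},x^{(2)},\dots$ of length $m$, padding with zeros. Apply Lemma~\ref{lem:main}, with $m$ in place of $n$, to each block and each chunk. The space $Z$ is the same for all chunks, so the errors of a block add up to a single $z\in Z$:
\begin{equation}\label{eq:chunks}
\ip{A_i,x}=\sum_{c=1}^{\lceil n/m\rceil}h_{i,c}\bigl(\phi_y(x^{(c)})\bigr)-z(y),\qquad\dim Z\le K/m.
\end{equation}

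\paragraph{Circuit upper bound (part (a)).}
Work over $\F_p$ with $p\in(n,2n]$. Use Setting A with $\eps=1/2$, so that $t=O(m^{1/4})$ and $K=m^{O(1)}$. Choose $m=n^{\Omega(1)}$ with $m\le K\le\sqrt n$. We count wires as if gates carried field elements; passing to bits costs a factor $O(\log n)$.

The middle layer has a gate for each entry of each sketch $\phi_y(x^{(c)})$, wired to its chunk. These gates use $O(Ktn)$ wires. It also has a gate for each coordinate of each block's error function, wired to all of $x$. There are $O(n/m)$ of these, using $O(n^2/m)$ wires. Output $i$ reads its $O(nt/m)$ sketch entries and the at most $K$ error coordinates of its block, and evaluates \eqref{eq:chunks}. The total is $O(Ktn+n^2t/m)=n^{2-\Omega(1)}$. \qed

\paragraph{Static data structure (part (b)).}
Work over $\F_p$ with $p\in(n,2n]$, in Setting A, with $\lambda=\lfloor\eps\ln n/(4\ln q)\rfloor$. For large enough $C$ we have $k\ge K^2$. Store all the sketches $\phi_y(x)$, and store each block's error function as in Lemma~\ref{lem:local}. This takes
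\[
O\bigl((Kt+kde^{-\lambda/100})\log n\bigr)=k/n^{\Omega_\eps(1)}
\]
bits. The matrix $A$ is fixed, so $h_i$ is part of the query algorithm. Evaluating \eqref{eq:row} reads $O((t+dq^{2\lambda})\log n)\le n^\eps$ bits, at positions depending only on $i$. \qed

\paragraph{Online matrix-vector multiplication (part (c)).}
By Chebyshev's estimates, the primes in $(\log n,O(\log n)]$ have product greater than $n$. So it suffices to compute $Ax$ modulo each such prime $p$. Use Setting B with $m=\lfloor2^{\beta\log n/\log\log n}\rfloor$, for a small constant $\beta>0$. Then $q\le p$, and both $K$ and $p^t$ are $2^{O(\log m\log\log n)}\le n^{0.01}$.

During preprocessing, run the greedy procedure of Claim~\ref{cl:code}. Find an information set for $Z$, and the linear map that extends values on it to all of $\cY$. Tabulate every $h_{i,c}$ on $\F_p^t$ from its defining formula. All of this takes polynomial time.

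Given $x$, compute all the sketches in time $O(Ktdn)$. Compute the sum over $c$ in \eqref{eq:chunks} for every row, using $O(n^2/m)$ table lookups. For the $O(n/m)$ rows whose labels are in the information set, compute $\ip{A_i,x}$ directly, and hence $z(y)$. Extend each block's $z$ to all of $\cY$, in total time $O(nK)$, and subtract. The time per prime is $O(n^2/m+n^{1.1})$. \qed

\section{Discussion}

\paragraph{Shorter advice.}
The advice in Theorem~\ref{thm:main}(a) is never shorter than $k^{1-O(1/\log(1/\eps))}$. Thus we do not refute hardness against advice of length $n^{1+\delta}$, or of length $k^{0.99}$ as in~\cite{Ko25}, and the Multiphase Conjecture is untouched. What we show is that a proof through the game cannot rest on the hypothesis $|U|=o(k)$ alone. It must also use an upper bound on $k$, or a stronger bound on $|U|$. We do not know whether the recent private information retrieval schemes of Ball, Podolskii and Prior~\cite{BPP26} can shorten the advice.

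\paragraph{A fixed polynomial.}
We also leave open whether the exponent of $k$ must grow as $\eps\to0$:
\begin{quote}
Is there a constant $\gamma$ such that, for $k=n^\gamma$, advice $o(k)$ and communication $n^{o(1)}$ suffice?
\end{quote}

\appendix
\section{Lower Bound with Side Information}

We prove Theorem~\ref{thm:lb}. Let $m=\lfloor\sqrt n\rfloor\ge2$, and identify a function $[m]\to[m]$ with its graph, viewed as a subset of $[n]$. We first give an entropy form of the corruption bound of Babai, Frankl and Simon~\cite{BFS86}.

\begin{lemma}\label{lem:corr}
Let $S,T:[m]\to[m]$ be independent random functions. Put $\Delta_S=m\log m-H(S)$ and $\Delta_T=m\log m-H(T)$. Then
\[
\Pr[S\cap T\ne\emptyset]\ \ge\ \Pr[S\cap T=\emptyset]-\sqrt{\Delta_S/m}-\sqrt{\Delta_T/m}.
\]
\end{lemma}
\begin{proof}
Condition on the values of $S$ and $T$ at all positions before $a$. Let $P,Q$ be the conditional laws of $S(a),T(a)$, and let $\alpha_a,\beta_a$ be their total variation distances from uniform. Apply $uv\ge u+v-1$ to $u=\min\{mP(b),1\}$ and $v=\min\{mQ(b),1\}$, and sum over $b$. This gives $\sum_bP(b)Q(b)\ge(1-\alpha_a-\beta_a)/m$. Summing over the position $a$ of the first agreement,
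\[
\Pr[S\cap T\neq\emptyset]\ge\frac1m\sum_{a=1}^m\bigl(\Pr[\text{no agreement before }a]-\E\alpha_a-\E\beta_a\bigr).
\]
Each probability on the right is at least $\Pr[S\cap T=\emptyset]$. By Pinsker's inequality, concavity and the chain rule, $\frac1m\sum_a\E\alpha_a\le\sqrt{\Delta_S/m}$. The same holds for $\beta_a$ and $\Delta_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $S_1,\dots,S_k,T$ be independent uniformly random functions $[m]\to[m]$. Write $V_i=(S_i,W_i)$ and $Y=(T,U)$, and let $p=100(|U|+n)\le k/2$. Independently of the inputs, choose a uniformly random sequence $i_1,\dots,i_p$ of distinct indices and a uniform $\ell\in[p]$. Put $i=i_\ell$, $J=\{i_1,\dots,i_{\ell-1}\}$, and
\[
\Lambda=(\ell,i_1,\dots,i_\ell,V_J).
\]
The set $T$ is independent of $\Lambda$. The chain rule along $i_1,\dots,i_p$ gives
\begin{equation}\label{eq:corr}
I(V_i;Y\mid\Lambda)\le H(Y)/p\le1/100.
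\end{equation}
For each fixed $J$, independence of the sets gives $\sum_{i'\notin J}I(S_{i'};V_J)\le H(W_J)\le pL$. Since $i$ is uniform outside $J$,
\begin{equation}\label{eq:info}
I(S_i;\Lambda)\le\frac{pL}{k-p}\le\frac{2pL}{k}.
\end{equation}

Now change the experiment. Sample $\Lambda$, then sample $V_i$ and $Y$ \emph{independently} from their laws given $\Lambda$, and run the protocol. (Define the players' bits arbitrarily in situations that never arise in the real game.) By \eqref{eq:corr} and Pinsker's inequality, the error probability is at most $1/10$.

In the new experiment, $S_i$ and $T$ are independent and uniform, so they are disjoint with probability $(1-1/m)^m\ge1/4$. Let $\Xi=(\Lambda,\Pi)$. By the rectangle property, $S_i$ and $T$ are also independent given $\Xi$. By \eqref{eq:info} and the independence of $T$ and $\Lambda$, both $I(S_i;\Xi)$ and $I(T;\Xi)$ are at most
\[
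\kappa=|\Pi|+2pL/k.
\]

Apply Lemma~\ref{lem:corr} conditioned on each value of $\Xi$. Whichever answer $\Xi$ dictates, the conditional error is at least $\Pr[S_i\cap T=\emptyset\mid\Xi]-\sqrt{\Delta_{S_i}/m}-\sqrt{\Delta_T/m}$. The two deficiencies average to $I(S_i;\Xi)$ and $I(T;\Xi)$. By concavity, $1/10\ge1/4-2\sqrt{\kappa/m}$, and so $\kappa\ge m/200$.
\end{proof}

\begin{thebibliography}{BGKL03}
\bibitem[BFS86]{BFS86} L.~Babai, P.~Frankl and J.~Simon. Complexity classes in communication complexity theory. \emph{FOCS}, 1986.
\bibitem[BGKL03]{BGKL03} L.~Babai, A.~G\'al, P.~Kimmel and S.~Lokam. Communication complexity of simultaneous messages. \emph{SIAM J. Comput.}, 2003.
\bibitem[BPP26]{BPP26} M.~Ball, V.~Podolskii and M.~Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483.
\bibitem[BT94]{BT94} R.~Beigel and J.~Tarui. On ACC. \emph{Computational Complexity}, 1994.
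\bibitem[CEEP16]{CEEP16} A.~Chattopadhyay, J.~Edmonds, F.~Ellen and T.~Pitassi. Upper and lower bounds on the power of advice. \emph{SIAM J. Comput.}, 2016.
\bibitem[CLP17]{CLP17} E.~Croot, V.~Lev and P.~Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \emph{Ann. of Math.}, 2017.
\bibitem[DL20]{DL20} P.~Dvo\v r\'ak and B.~Loff. Lower bounds for semi-adaptive data structures via corruption. arXiv:2005.02238.
\bibitem[Dru12]{Dru12} A.~Drucker. Limitations of lower-bound methods for the wire complexity of Boolean operators with arbitrary gates. \emph{CCC}, 2012.
\bibitem[JS10]{JS10} S.~Jukna and G.~Schnitger. Circuits with arbitrary gates for random operators. arXiv:1004.5236.
\bibitem[Ko25]{Ko25} Y.~K. Ko. Lower bounds for linear operators. arXiv:2509.02730.
\bibitem[Ko26a]{Ko26a} Y.~K. Ko. An $\Omega((\log n/\log\log n)^2)$ cell-probe lower bound for dynamic Boolean data structures. arXiv:2603.25914.
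\bibitem[Ko26b]{Ko26b} Y.~K. Ko. Unconditional Boolean dynamic lower bounds from disjointness. arXiv:2610.10904.
\bibitem[KW20]{KW20} Y.~K. Ko and O.~Weinstein. An adaptive step toward the Multiphase Conjecture. \emph{FOCS}, 2020. arXiv:1910.13543.
\bibitem[LVW17]{LVW17} T.~Liu, V.~Vaikuntanathan and H.~Wee. Conditional disclosure of secrets via non-linear reconstruction. \emph{CRYPTO}, 2017.
\bibitem[LW17]{LW17} K.~G. Larsen and R.~Williams. Faster online matrix-vector multiplication. \emph{SODA}, 2017.
\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 1994.
\bibitem[Pat10]{Pat10} M.~\Pat. Towards polynomial lower bounds for dynamic problems. \emph{STOC}, 2010.
\bibitem[WY05]{WY05} D.~Woodruff and S.~Yekhanin. A geometric approach to information-theoretic private information retrieval. \emph{CCC}, 2005.
\end{thebibliography}

\end{document}
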